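\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\T}{{\bf T}}
\newcommand{\E}{{\bf E}}
\newcommand{\gl}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{{\rm vol}}

\begin{document}

\begin{center}
{\Large\bf On translation symmetry breaking\\ in the hard-core model}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that a hard-core gas in the continuum can have Gibbs measures that break translation symmetry.

The particles live in $\R^m\times\R^k$. Each consists of a box in $\R^m$, whose side lengths are {\em a priori} independent exponentials, and a height $t\in\R^k$. Two particles exclude each other if their boxes meet and the difference of their heights lies in a given bounded set $D$.

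\medskip\noindent
{\bf Theorem}
If $m\geq 3$ and $D=\{a<|t|<b\}$ with $0<a<b$, then at every sufficiently large activity there is a Gibbs measure that is invariant under all translations of $\R^m$, but under only a discrete group of translations of $\R^k$.

\medskip\noindent
The same proof gives, in each dimension $d\geq4$, a gas of non-overlapping solid bodies that breaks translation symmetry. A related argument shows that for $d\geq 4$ the hard-core model on $\Z^d$ has infinitely many extremal Gibbs measures as soon as it has two, and that the Ising model has interface states at every subcritical temperature.
\end{abstract}

\section{Introduction}

The particles of a hard-core gas obey a single rule: certain pairs of them may not be present together. The model is studied because this rule alone is believed to make the gas freeze.

On $\Z^d$, a configuration is an independent set $I$, with weight $\gl^{|I|}$. Dobrushin \cite{Dob68} showed that when the activity $\gl$ is large the particles favor one of the two sublattices, so that there is more than one Gibbs measure. Galvin and Kahn \cite{GK} proved that $\gl>Cd^{-1/4}\log^{3/4}d$ is enough. After an improvement by Peled and Samotij \cite{PS}, Hadas and Peled \cite{HP} reached $\gl>Cd^{-1}\log d$, which is within a logarithm of the truth.

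In all these results the lattice supplies the crystal in advance, and the broken symmetry is discrete. The phenomenon being imitated is of another kind. Particles that move freely in $\R^d$, with a short-range interaction invariant under {\em all} translations, are expected to have Gibbs measures that are not translation invariant. Proving this is a central part of the crystal problem at positive temperature; see \cite{BL} for a survey.

Several continuum systems are known to have phase transitions, for instance those of \cite{Ruelle,LMP,DGJ,DRC,OAI}, but the phases found there are distinguished by density, composition or orientation. Hard spheres have a transition in the hyperbolic plane \cite{BMP}, while the Euclidean case is open. Crystalline order is known for some long-range interactions \cite{Kunz,AM,Israel}, and for models that fix a reference lattice or restrict the defects \cite{HMR,GT}. In the Euclidean plane, short-range systems of the usual kinds cannot break translation symmetry at all \cite{FP,Rich}.

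One can also manufacture modulated states from a ferrofluid \cite{GZ} by twisting its spins, though such states remain invariant under translations combined with spin rotations. Apart from this device, we know of no short-range particle system in $\R^d$, with all defects allowed, that has been shown to break translation symmetry. Here we give a family of them.

\bigskip
Write $\R^d=\R^m\times\R^k$, and call the first factor {\em horizontal} and the second {\em vertical}. A {\em particle} is a pair $p=(B,t)$, where $B=\prod_{i=1}^m[x_i,x_i+\ell_i]$ is a horizontal box and $t\in\R^k$ is its {\em height}. We think of $p$ as occupying $B\times\{t\}$. The reference measure on particles is
$$
\nu(dp)=dt\prod_{i=1}^m e^{-\ell_i}\,d\ell_i\,dx_i\qquad(\ell_i>0).
$$
Fix a bounded Borel set $D=-D\subset\R^k$. Distinct particles $(B,t)$ and $(B',t')$ {\em conflict} if
$$
B\cap B'\neq\emptyset\quad\mbox{and}\quad t-t'\in D,
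$$
and a set of particles is {\em independent} if it contains no conflicting pair. Two cases are of particular interest.

\medskip\noindent
{\em Hard bodies.} If $D=Q-Q$ for a compact $Q\subset\R^k$, then independence says that the solids $B\times(t+Q)$ are disjoint.

\medskip\noindent
{\em Shells.} If $D=\{a<|t|<b\}$, then each particle has a core $B\times\{t\}$ and a shell $B\times(t+D)$, and no core may touch a shell. This is the Widom--Rowlinson rule, applied to molecules with two parts.

\medskip
A {\em Gibbs measure} with activity $\gl$ is the law of a random independent set $\omega$ with the following properties for each bounded $\Delta\subset\R^d$. Only finitely many particles of $\omega$ meet $\Delta$; and given the particles not contained in $\Delta$, those contained in $\Delta$ form a Poisson process of intensity $\gl\nu$, conditioned on the independence of $\omega$. For small $\gl$ there is just one Gibbs measure (this follows from \cite{BeLa}, and will not be used), and it is translation invariant. Our main result is

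\begin{thm}\label{main}
{\rm (a)} Let $m\geq3$, $k\geq1$ and $D=\{a<|t|<b\}$ with $0<a<b$. For all sufficiently large $\gl$ there is a Gibbs measure that is invariant under horizontal translations and whose vertical periods form a discrete group.

\smallskip\noindent
{\rm (b)} Let $d\geq4$ and $k=1$. There is a $\gl_0$ such that, for every $\gl_1>\gl_0$, some finite union of intervals $Q$ has the following property: the gas of hard bodies $B\times(t+Q)$ in $\R^d$ has, for each $\gl\in[\gl_0,\gl_1]$, a Gibbs measure that is not translation invariant. If $d\geq6$, the same holds with $k=3$ and $Q$ a connected polyhedron.
\end{thm}

Thus the gas in (a) has uncountably many Gibbs measures, and it breaks the continuous symmetry in all but three of the $d$ directions if we take $m=3$. We should be clear about what is not proved. The argument does not reach $d=3$. The particles are not all of the same size, and the exponential law of their sides is essential. And we do not show that the frozen density profile is periodic.

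\bigskip
The statistic that detects the order is
$$
N_U(x)=|\{(B,t)\in\omega: x\in B,\ t\in U\}|\qquad(x\in\R^m,\ U\subset\R^k),
$$
with $N_U=N_U(0)$. Its mean is at most $\gl|U|$ under any Gibbs measure. Most of the paper is concerned with the following statement.

\begin{thm}\label{quant}
For $m\geq3$, $k\geq1$ and $r,R>0$ there is a $c>0$ for which the following holds. Suppose
\begin{equation}\label{hyp}
D\subset(-R,R)^k\quad\mbox{and}\quad \gl\,|D\cap[-r,r]^k|\leq1,
\end{equation}
and let $U,V\subset\R^k$ be disjoint bounded Borel sets with $|U|>0$ and $U-V\subset D$. Then there is a horizontally invariant Gibbs measure with
\begin{equation}\label{concl}
\E N_U\geq c\gl|U|\quad\mbox{and}\quad \E N_V\leq c^{-1}\sqrt{|V|/|U|}.
\end{equation}
\end{thm}

Let us see that this contains Theorem~\ref{main}. For (a), take $R=b$ and $r<a/\sqrt k$, so that (\ref{hyp}) holds for all $\gl$. With $\rho=(b-a)/8$, let
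$$
U=\{|t|\leq\rho\},\qquad V=\{t: \big||t|-(a+b)/2\big|\leq2\rho\}.
$$
For large $\gl$, (\ref{concl}) gives $\E N_U>\E N_V$. A nonzero vertical period of length less than $\rho$ would have a multiple $s$ with $U+s\subset V$, so there is no such period.

For (b), take $r=1$, $R=5$ and, for $n\geq2$,
$$
Q=[0,1/n]\cup\bigcup_{j=0}^{n-1}[3+j/n,\ 3+j/n+n^{-2}].
$$
Then $D=Q-Q$ contains $[3,7/2]$, and $|D\cap[-1,1]|\leq6/n$. So Theorem~\ref{quant} applies for $\gl\leq n/6$, with $U=[13/4,7/2]$ and its translate $V=[0,1/4]$. It gives $\E N_U>\E N_V$ whenever $\gl>4/c^2$, and $c$ does not depend on $n$.

For the connected version, let $Q\subset\R^3$ be the sum of $[0,\eta]^3$ and
$$
\big([0,1]\times\{0\}\times\{0\}\big)\cup\big(\{0\}\times\{0\}\times[0,3]\big)\cup\big(\{0\}\times[0,1]\times[3,4]\big).
$$
Here $D$ contains the cube $[-1,0]\times[0,1]\times[3,4]$, while $|D\cap[-1,1]^3|\leq16\eta$ for small $\eta$. We take $V=[0,1/2]^3$ and $U=V+(-1/2,1/2,7/2)$, and argue as before.

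\bigskip
The mechanism behind Theorem~\ref{quant} is that three directions with good reflection properties force each horizontal layer to be homogeneous. This also says something new about the lattice model. Split $\Z^d$ into layers $\Z^{d-1}\times\{t\}$. Let $Y_t^n$ be the average of $(-1)^{v_1+\cdots+v_d}1_{\{v\in I\}}$ over $v\in[0,2n)^{d-1}\times\{t\}$, and let $Y_t=\lim_n Y_t^n$. Under the limiting measures $\mu^e$ and $\mu^o$ with even and odd boundary conditions, each $Y_t$ equals a constant, $y^*$ or $-y^*$ respectively. There is a phase transition iff $y^*>0$ (see \cite{BS}).

\begin{thm}\label{lattice}
Let $d\geq4$, and suppose the hard-core model on $\Z^d$ has a phase transition at $\gl$. For each $s\in(-y^*,y^*)$ there is a Gibbs measure under which the $Y_t$ are a.s.\ constants $y_t$, nondecreasing in $t$, with $y_{-1}\leq s\leq y_0$. In particular there are infinitely many extremal Gibbs measures.
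\end{thm}

For $d=2$, in contrast, there are never more than two \cite{GH}. We expect that $y_t$ is always nonconstant, so that the measure describes a rigid interface, but we can prove this only for the Ising model, where more is known about the invariant measures.

\begin{cor}\label{ising}
For $d\geq4$ and every $\beta>\beta_c(d)$, the nearest neighbor Ising ferromagnet on $\Z^d$ has a Gibbs measure that is not translation invariant.
\end{cor}

This was known for large $\beta$ \cite{Dob72} and for $\beta>\beta_c(d-1)$ \cite{vB}. Its validity up to the critical point is the long-predicted absence of roughening above three dimensions, of which we have not found an earlier proof.

\bigskip
Our proofs are infrared bounds, in the tradition of Fr\"ohlich, Simon and Spencer \cite{FSS}. That method is normally unavailable for particles in the continuum, because a particle that straddles a mirror destroys reflection positivity. The new point is that a box with exponential sides does not: given that it crosses a coordinate hyperplane, its two halves are independent and identically distributed. In fact each horizontal coordinate turns out to be the time parameter of a reversible Markov chain. Since the vertical directions play no part in this, we are free to put a freezing mechanism there.

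Lemma~\ref{loop} is a form of the double commutator estimates familiar from quantum spin systems \cite{DLS,Bj}. The use of an infrared bound to compare local quantities with their spatial averages follows Biskup and Chayes \cite{BC}. The combination of axial and diagonal spectral representations in Section~\ref{mirrors} is adapted from Aizenman and Duminil-Copin \cite{ADC}.

\bigskip\noindent{\em Usage}

We write $|\cdot|$ for Lebesgue measure, cardinality or Euclidean length, as appropriate, and $e_1,e_2,\ldots$ for the standard basis vectors. In Section~2, $o(1)$ refers to $L\to\infty$ with the model fixed.

\section{Proof of Theorem~\ref{quant}}

\subsection{Preliminaries}

Let $\T=\R/L\Z$. Let $H$ be a real symmetric matrix, indexed by a finite set, with nonnegative entries off the diagonal. A {\em loop} is a right-continuous step function $X$ from $\T$ to the index set. The {\em loop measure} of $H$ has density
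$$
\exp\Big(\int_\T H(X_s,X_s)\,ds\Big)\prod_{{\rm jumps}\ s}H(X_{s-},X_s)
$$
with respect to Lebesgue measure on the jump times and counting measure on the values. Expanding $e^{sH}$ in the off-diagonal part of $H$ shows that the total mass is $Z_H={\rm tr}\,e^{LH}$, and that after normalization
\begin{equation}\label{two}
\Pr(X_0=I,\ X_s=J)=Z_H^{-1}e^{sH}(I,J)\,e^{(L-s)H}(J,I)\qquad(0\leq s\leq L).
\end{equation}

\begin{lemma}\label{loop}
Under the normalized loop measure, for any complex function $A$ on the index set and any $\xi\in(2\pi/L)\Z$,
$$
\xi^2\,\E\Big|\int_\T A(X_s)e^{-i\xi s}ds\Big|^2\leq\E\sum_{{\rm jumps}\ s}|A(X_s)-A(X_{s-})|^2 .
$$
\end{lemma}

\begin{proof}
Let $(u_a)$ be a real orthonormal eigenbasis of $H$, with eigenvalues $h_a$, and put $A_{ab}=\sum_IA(I)u_a(I)u_b(I)$. By (\ref{two}),
$$
g(s):=\E A(X_s)\overline{A(X_0)}=Z_H^{-1}\sum_{a,b}|A_{ab}|^2e^{sh_a+(L-s)h_b}.
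$$
So $g$ is real and $g(s)=g(L-s)$. By rotation invariance, the left side of the lemma is $L\xi^2\int_0^Lg(s)\cos(\xi s)\,ds$.

For $y(s)=e^{sh_a+(L-s)h_b}$, two integrations by parts give
$$
\big(\xi^2+(h_a-h_b)^2\big)\int_0^Ly(s)\cos(\xi s)\,ds=y'(L)-y'(0)\geq0 .
$$
Hence the left side of the lemma is at most $L(g'(L)-g'(0))=-2Lg'(0)$. Finally, $2g(0)-2g(s)=\E|A(X_s)-A(X_0)|^2$, so (\ref{two}) gives
$$
-2Lg'(0)=LZ_H^{-1}\sum_{I\neq J}|A(I)-A(J)|^2H(I,J)\,e^{LH}(J,I),
$$
which is the right side.
\end{proof}

\subsection{To prove}

Let $N_U^n$ be the average of $N_U(x)$ over $x\in[0,n]^m$, and set $f_U=\limsup_nN_U^n$. Under a horizontally invariant Gibbs measure, the ergodic theorem says that $N^n_U\to f_U$ a.s.\ and in $L^2$, and that $f_U$ is the conditional expectation of $N_U$ given the horizontally invariant events. We will obtain Theorem~\ref{quant} from

\begin{prop}\label{goal}
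Assume $m\geq3$ and {\rm(\ref{hyp})}. There is a translation-invariant Gibbs measure such that, for every bounded Borel $U\subset\R^k$,
\begin{equation}\label{fluct}
\E(N_U-f_U)^2\leq3\gl|U|
\end{equation}
and
\begin{equation}\label{dens}
\E N_U\geq c_0\gl|U|,
\end{equation}
where $c_0>0$ depends only on $m,k,r,R$.
\end{prop}

The first inequality is the main one. It says that, whatever the interaction does, the fluctuations of $N_U(x)$ about its horizontal average have at most three times the variance they would have in an ideal gas. On the other hand, $N_U(x)$ and $N_V(x)$ are never both nonzero. So for large $\gl$ the horizontal averages themselves must choose between $U$ and $V$.

We prove versions of (\ref{fluct}) and (\ref{dens}) on a torus in Sections~\ref{torus}--\ref{density}, and remove the torus in Section~\ref{limit}.

\subsection{Boxes on a torus}\label{torus}

Let $L$ be a large multiple of $r+R$, and put $\eps=e^{-L/2}$. To keep the Markov property exact on a circle, we must allow a few shapes besides arcs.

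A {\em side} is a set $S\subset\T$ that is empty, or all of $\T$, or a union of $j(S)\geq1$ disjoint closed arcs; in the first two cases $j(S)=0$. Let $\sigma$ be the measure on sides with density
$$
\eps^{j(S)-1}e^{-|S|}
$$
with respect to Lebesgue measure on the endpoints. In particular $\emptyset$ and $\T$ are atoms, of masses $\eps^{-1}$ and $\eps^{-1}e^{-L}$. Identifying a side with its indicator, we see that $\eps\sigma$ is the loop measure of
\begin{equation}\label{H0}
\begin{pmatrix}0&\sqrt\eps\\ \sqrt\eps&-1\end{pmatrix}.
\end{equation}

In terms of left endpoints and lengths, the part of $\sigma$ with $j\geq1$ arcs is at most $(\eps^{j-1}/j!)\prod_{i\leq j}e^{-\ell_i}d\ell_i\,dx_i$. Write $\widehat S(\xi)=\int_Se^{-i\xi x}dx$. Then $|\widehat S(\xi)|^2$ is at most $j$ times the sum of the corresponding quantities for the arcs of $S$, and
$$
\int_0^\infty\Big|\int_0^\ell e^{-i\xi x}dx\Big|^2e^{-\ell}d\ell=\frac2{1+\xi^2}.
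$$
Since $\eps L\to0$, and $\widehat\T(\xi)=0$ for $\xi\neq 0$, summing over $j$ gives
\begin{equation}\label{side}
\int j\,d\sigma\leq(1+o(1))L,\qquad\int|\widehat S(\xi)|^2d\sigma\leq(1+o(1))\frac{2L}{1+\xi^2},
\end{equation}
uniformly in $\xi\in(2\pi/L)\Z$. In the same way, the nonempty sides other than single arcs shorter than $L/4$ have total mass at most $e^{-L/5}$.

A {\em torus particle} consists of sides $S_1,\ldots,S_m$ and a height $t\in\T^k$. Its ``box'' is $B=S_1\times\cdots\times S_m$, and its reference measure $\nu_L$ is the product of $m$ copies of $\sigma$ and Lebesgue measure. Conflicts and $N_U(x)$ are defined as before. Let $\mu_L$ be the Poisson process of intensity $\gl\nu_L$ conditioned to be independent. It is invariant under the translations of $\T^d$ and the permutations of the horizontal coordinates.

Call a particle {\em void} if $B=\emptyset$, {\em ordinary} if each $S_i$ is an arc shorter than $L/4$, and {\em exceptional} otherwise. Void particles conflict with nothing and contribute to no $N_U(x)$. The exceptional ones have total measure
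\begin{equation}\label{exc}
O(L^{d-1}e^{-L/5})=o(1).
\end{equation}

A subset of an independent set is independent, so prescribing some of the particles can only reduce the partition function of the rest. Hence for $F\geq0$,
\begin{equation}\label{dom}
\E\sum_{p\in\omega}F(p)\leq\gl\int F\,d\nu_L .
\end{equation}
For the same reason, the restriction of $\omega$ to a set ${\cal A}$ of particles has density at most $e^{\gl\nu_L({\cal A})}$ with respect to the Poisson process of intensity $\gl\nu_L$ on ${\cal A}$.

\subsection{Fluctuations}

Fix a bounded $U$, regarded as a subset of $\T^k$. For $\xi\in(2\pi/L)\Z^m$ let
$$
\widehat N(\xi)=\int_{\T^m}N_U(x)e^{-i\xi\cdot x}dx=\sum_{p\in\omega}1_U(t^p)\prod_{i=1}^m\widehat{S_i^p}(\xi_i).
$$

Label the particles at random, and condition on their number and on all their data except the first sides $S_1^p$. Form a graph $\Gamma$ on the labels by joining $p$ and $q$ if
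$$
t^p-t^q\in D\quad\mbox{and}\quad S_i^p\cap S_i^q\neq\emptyset\ \mbox{ for all }i\geq2 .
$$
Up to a null set, the configuration is independent exactly when, for every $s\in\T$,
$$
X_s:=\{p:s\in S_1^p\}
$$
is an independent set of $\Gamma$. Without this constraint the first sides would be independent loops for the matrix (\ref{H0}). So the conditional law of $X$ is the normalized loop measure of the symmetric matrix $H$, indexed by the independent sets of $\Gamma$, with
$$
H(I,I)=-|I|,\qquad H(I,J)=\sqrt\eps\ \mbox{ if }|I\triangle J|=1,
$$
and all other entries zero.

Apply Lemma~\ref{loop} to
$$
A(I)=\sum_{p\in I}1_U(t^p)\prod_{i\geq2}\widehat{S_i^p}(\xi_i).
$$
The integral in the lemma, at frequency $\xi_1$, is $\widehat N(\xi)$. Each jump of $X$ involves a single particle, and particle $p$ accounts for $2j(S_1^p)$ jumps. Averaging over the conditioning, and then using (\ref{dom}) and (\ref{side}), we get
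\begin{align*}
\xi_1^2\,\E|\widehat N(\xi)|^2&\leq\E\sum_{p\in\omega}2j(S_1^p)\,1_U(t^p)\prod_{i\geq2}|\widehat{S_i^p}(\xi_i)|^2\\
&\leq(1+o(1))\,2\gl|U|L^m\prod_{i\geq2}\frac2{1+\xi_i^2}.
\end{align*}
Any horizontal coordinate can play the role of the first. Choosing one for which $|\xi_i|$ is largest, we find that for $\xi\neq0$,
\begin{equation}\label{IR}
\E|\widehat N(\xi)|^2\leq(1+o(1))\,\gl|U|L^m\gamma(\xi),\qquad
\gamma(\xi):=\Big(1+\frac1{\|\xi\|_\infty^2}\Big)\prod_{i=1}^m\frac2{1+\xi_i^2}.
\end{equation}

This is where we need $m\geq3$. Let $\Xi$ be a vector of $m$ independent standard Cauchy variables. Then $\Pr(\|\Xi\|_\infty\leq s)\leq\min\{1,(2s/\pi)^3\}$, so
$$
\frac1{(2\pi)^m}\int\gamma=1+\int_0^\infty\frac2{s^3}\Pr(\|\Xi\|_\infty\leq s)\,ds\leq1+\frac{12}{\pi^2}<3 .
$$
The Riemann sums $L^{-m}\sum_{\xi\neq0}\gamma(\xi)$ converge to $(2\pi)^{-m}\int\gamma$ by dominated convergence, since $\gamma$ varies by a bounded factor on each cell of the grid other than the one at the origin.

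Let $\overline N$ be the average of $N_U(x)$ over $\T^m$. By translation invariance, Parseval's identity and (\ref{IR}), for large $L$,
$$
\E N_U^2-\E\overline N^2=L^{-2m}\sum_{\xi\neq0}\E|\widehat N(\xi)|^2\leq3\gl|U| .
$$
As $\overline N$ is an average of translates of $N_U^n$, we have $\E\overline N^2\leq\E(N_U^n)^2$. Therefore, for each $n$ and large $L$,
\begin{equation}\label{fluctL}
\E N_U^2-\E(N_U^n)^2\leq3\gl|U| .
\end{equation}

\subsection{Density}\label{density}

Discard the void particles, and let $Z$ be the partition function of the others: the sum over $n$ of $\gl^n/n!$ times the $\nu_L^n$-measure of the independent $n$-tuples.

Let ${\cal A}$ consist of the ordinary particles with all sides of length at most $1$ and with height in $(r+R)\Z^k+[0,r]^k$. Then
$$
\nu_L({\cal A})=\kappa L^d,\qquad \kappa=(1-1/e)^m\big(r/(r+R)\big)^k .
$$
If two members of ${\cal A}$ conflict, their heights lie in the same cube of this array, and so differ by an element of $D\cap[-r,r]^k$. By (\ref{hyp}), each member of ${\cal A}$ therefore conflicts with a subset of ${\cal A}$ of measure at most $2^m/\gl$.

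Put $n=\lfloor2^{-m-1}\gl\kappa L^d\rfloor$. If we choose $n$ members of ${\cal A}$ in succession, avoiding conflicts, then at each step at least half of ${\cal A}$ is available. Hence
\begin{equation}\label{Zlow}
Z\geq\frac{(\gl\kappa L^d/2)^n}{n!}\geq2^{mn}\geq e^n .
\end{equation}

We must check that this large partition function is not due to tiny boxes. Choose $K$, depending only on $m$ and $\kappa$, with
$$
\int_{\R_+^m}e^{-K\ell_1\cdots\ell_m}\,e^{-\ell_1-\cdots-\ell_m}\,d\ell\leq2^{-m-2}\kappa .
$$
Let $W$ be the sum of the volumes of the boxes in $\omega$. Dropping the independence constraint and using (\ref{exc}), we have
$$
\E e^{-KW}\leq Z^{-1}\exp\Big(\gl\int_{B\neq\emptyset}e^{-K|B|}d\nu_L\Big)\leq Z^{-1}\exp\big(2^{-m-2}\gl\kappa L^d+o(1)\big).
$$
Jensen's inequality and (\ref{Zlow}) now give $K\,\E W\geq(2^{-m-2}\gl\kappa-o(1))L^d$. By translation invariance $\E N_U=|U|L^{-d}\,\E W$, so, with $c_0=2^{-m-2}\kappa/K$,
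\begin{equation}\label{densL}
\E N_U\geq(c_0-o(1))\gl|U| .
\end{equation}

\subsection{Infinite volume}\label{limit}

By (\ref{exc}) and (\ref{dom}), with probability $1-o(1)$ the sample from $\mu_L$ has no exceptional particles. Fix a bounded $\Delta\subset\R^d$, and let ${\cal A}_\Delta$ be the set of particles in $\R^d$ that meet it; note that $\nu({\cal A}_\Delta)<\infty$. For large $L$, the ordinary torus particles meeting $\Delta$ correspond, in a measure-preserving way, to the members of ${\cal A}_\Delta$ with sides shorter than $L/4$.

So $\mu_L$ induces a law on finite subsets of ${\cal A}_\Delta$. By the remark after (\ref{dom}), its density with respect to the Poisson process is bounded uniformly in $L$. Weak-$*$ compactness in $L^\infty$ and a diagonal argument give a subsequence along which these laws converge on all events, for every $\Delta$. The limits are consistent, and define a translation-invariant law $\mu$ on independent sets.

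The particles contained in $\Delta$ can conflict only with particles meeting a fixed bounded neighborhood of $\Delta$. So the Gibbs property for $\Delta$ can be tested on local events, and it passes from $\mu_L$ to $\mu$.

Finally, $N_U$ and $N_U^n$ are at most the number of particles meeting a bounded set, and this number has all moments bounded uniformly in $L$. Hence (\ref{fluctL}) and (\ref{densL}) pass to the limit. The second gives (\ref{dens}). Letting $n\to\infty$ in the first gives
$$
\E(N_U-f_U)^2=\E N_U^2-\E f_U^2\leq3\gl|U| .
$$
This proves Proposition~\ref{goal}.\qed

\subsection{Finally}

Let $\mu$ be as in Proposition~\ref{goal}, and $U,V$ as in Theorem~\ref{quant}. The value of $f_U$ is unaffected by changing finitely many particles. So if we condition $\mu$ on an event of positive probability determined by $f_U$, the result is again a Gibbs measure. It is also horizontally invariant, and under it $N_U$ and $N_V$ have the same means as $f_U$ and $f_V$. In particular, since $\E N_U\leq\gl|U|$ for every Gibbs measure, $f_U\leq\gl|U|$ a.s.

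Two particles counted by $N_U$ and $N_V$ would conflict, so $N_UN_V=0$. Since $N_U-f_U$ and $N_V-f_V$ are orthogonal to all invariant functions, (\ref{fluct}) and Cauchy--Schwarz give
\begin{equation}\label{prod}
\E f_Uf_V=-\E(N_U-f_U)(N_V-f_V)\leq3\gl\sqrt{|U||V|}.
\end{equation}

Let ${\cal F}=\{f_U\geq c_0\gl|U|/2\}$. By (\ref{dens}) and the bound $f_U\leq\gl|U|$, we have $\mu({\cal F})\geq c_0/2$. Under $\mu(\cdot\mid{\cal F})$, the mean of $N_U$ is at least $c_0\gl|U|/2$. By (\ref{prod}), the mean of $N_V$ is at most
$$
\frac{\E f_Uf_V}{\mu({\cal F})\,c_0\gl|U|/2}\leq\frac{12}{c_0^2}\sqrt{\frac{|V|}{|U|}} .
$$
This is (\ref{concl}), and the proofs of Theorems~\ref{quant} and~\ref{main} are complete.\qed

\section{Proof of Theorem~\ref{lattice}}

\subsection{Preliminaries}

Now $m=d-1\geq3$, and ``horizontal'' refers to the first $m$ coordinates. Say that one independent set is larger than another if it has more even vertices and fewer odd ones, in the sense of inclusion. We allow the activity to vary from vertex to vertex. {\em Field $h$} at a vertex means activity $\gl e^h$ if the vertex is even and $\gl e^{-h}$ if it is odd. The following facts are standard (see \cite{BS,Georgii}).

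\medskip\noindent
(F1) For any fields there are a stochastically largest and a smallest Gibbs measure. The largest is extremal, increases with the fields, and is the limit of the finite-volume measures with even boundary condition along any exhausting sequence. The analogous statements hold for the smallest.

\medskip\noindent
(F2) For constant field $h$, the mean of $Y_0$ under any Gibbs measure invariant under even translations is a subgradient of the pressure, which is convex in $h$. So this mean is at least $y^*$ if $h>0$, and at most $-y^*$ if $h<0$.

\subsection{Mirrors}\label{mirrors}

The next lemma takes the place of (\ref{fluct}).

\begin{lemma}\label{layers}
There are $\delta_n\to0$, depending only on $m$, such that if the field is constant on each layer, then the largest Gibbs measure satisfies ${\rm Var}(Y_t^n)\leq\delta_n$ for all $t$ and $n$.
\end{lemma}

\begin{proof}
By (F1) the measure is invariant under every horizontal isometry of the lattice that preserves parity. Fix a vertex $v$, and for horizontal $x\in\Z^m$ let
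$$
\phi_x=1_{\{v+2x\in I\}}-\Pr(v\in I).
$$
Let $\Sigma$ be the spectral measure of this stationary field, on $[-\pi,\pi]^m$ with opposite faces identified. Its total mass is at most $1$, and it has no atom at $0$ because the measure is extremal. We will show that
\begin{equation}\label{spec}
\Sigma(d\xi)\leq C\|\xi\|_\infty^{-2}\,d\xi,
\end{equation}
where $C$ denotes constants depending only on $m$. Since $\|\xi\|_\infty^{-2}$ is integrable, dominated convergence then bounds the variance of the average of $\phi$ over $[0,n)^m$ by a quantity that depends only on $m$ and $n$ and tends to $0$. This suffices, because $Y_t^n-\E Y_t^n$ is a signed average of $2^m$ such averages.

\medskip\noindent{\em One mirror direction.}
Let $\alpha$ be $e_i$ or $e_i+e_j$, with $i\neq j$ horizontal, and let $p\in\{0,1\}$. Reflection in the hyperplane $\{u:(u-v)\cdot\alpha=p|\alpha|^2\}$ preserves the lattice, the layers and parity, and no edge has its ends strictly on opposite sides. In a finite domain symmetric about this mirror, with even boundary condition, the two sides are thus conditionally independent and identically distributed, given the configuration on the mirror. So by (F1) our measure is reflection positive in it.

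For a finitely supported $(a_x)$ on $\alpha^\perp\cap\Z^m$, set $F_q=\sum_xa_x\phi_{x+q\alpha}$ and $g_q=\E F_q\overline{F_0}$. The reflection takes $F_q$ to $F_{p-q}$, so the matrices $(g_{q+q'-p})_{q,q'\geq p}$ are positive semidefinite for $p=0,1$. As $(g_q)$ is bounded, the solution of the Stieltjes moment problem gives $g_q=\int\tau^{|q|}$ for some positive measure on $\tau\in[0,1]$.

Now $g_q=\int|\widehat a(\xi)|^2e^{iq\alpha\cdot\xi}\,d\Sigma$, where $\widehat a(\xi)=\sum_xa_xe^{ix\cdot\xi}$. So the image of $|\widehat a|^2\Sigma$ under $\xi\mapsto\theta=\alpha\cdot\xi$ is a mixture of an atom at $0$ and the Poisson kernels
$$
P_\tau(\theta)=\frac{1-\tau^2}{(1-\tau)^2+2\tau(1-\cos\theta)},\qquad0\leq\tau<1 .
$$
These satisfy $(1-\cos\theta)P_\tau(\theta)\leq2P_\tau(\pi)\leq2P_\tau(\theta')$ for all $\theta,\theta'$.

Let $\Pi$ send $\xi$ to the pair consisting of its restriction to $\alpha^\perp\cap\Z^m$ (as a character) and $\theta$. Every nonnegative continuous function of the first component is a uniform limit of functions $|\widehat a|^2$. It follows that $(1-\cos\theta)\,\Pi_*\Sigma$ is at most twice any translate of $\Pi_*\Sigma$ in the variable $\theta$. The kernel of $\Pi$ is contained in $\{0,\pi\alpha\}$, and translating $\xi$ along $\alpha$ changes only $\theta$. Hence for closed $A$ and any real $s$,
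\begin{equation}\label{move}
\int_A(1-\cos\alpha\cdot\xi)\,d\Sigma\leq2\Sigma(A+s\alpha)+2\Sigma(A+(s+\pi)\alpha).
\end{equation}

\medskip\noindent{\em Combining directions.}
Let $A$ be a closed cube of side at most $1/4$ on which $|\xi_1|\geq\rho$. For a translate $A'$ of $A$, put
$$
M(A')=\sum_{u\in\{0,\pi\}^m}\Sigma(A'+u),
$$
and call $A'$ {\em $\alpha$-free} if $\alpha\cdot\xi$ stays at distance at least $1/4$ from $\pi\Z$ on it. By (\ref{move}), an $\alpha$-free $A'$ satisfies $M(A')\leq CM(A'+s\alpha)$ for every $s$. We claim that
\begin{equation}\label{chain}
\rho^2\Sigma(A)\leq CM(A+z)\qquad\mbox{for all }z\in\R^m .
\end{equation}

For $z\in\R e_1$ this follows from (\ref{move}). Suppose it holds on the span of $e_1,\ldots,e_{j-1}$. Let $z$ be in this span, and let $w\in\R$. Choose $s$ so that $A+z+se_1$ is $(e_1+e_j)$-free and $A+z+se_1+w(e_1+e_j)$ is $e_1$-free. This is possible, since the two conditions exclude subsets of $[0,2\pi)$ of measure at most $2$ and $3/2$. Starting from $A+z+se_1$, we may now move by $w(e_1+e_j)$, and then by any multiple of $e_1$, losing a constant factor each time. This gives (\ref{chain}) at $z+we_j$, and the claim follows by induction.

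Averaging (\ref{chain}) over $z$ gives $\Sigma(A)\leq C\rho^{-2}|A|$. The same holds with any coordinate in place of the first, which proves (\ref{spec}).
\end{proof}

\subsection{Finally}

For $h>0$, put field $h$ on the layers $t\geq0$ and field $-h$ on the layers $t<0$. Let $\mu_h$ be the largest Gibbs measure, and let $y_t(h)$ be the mean of $Y_t^n$, which does not depend on $n$. Translation by $e_1+e_d$ preserves parity and moves the plane at which the field changes sign. So by (F1), $y_t(h)$ is nondecreasing in $t$.

View $\mu_h$ from the vertex $t(e_1+e_d)$ and let $t\to\infty$. Any limit is a Gibbs measure for the constant field $h$, so it dominates the smallest such measure. By (F2), $\lim_{t\to\infty}y_t(h)\geq y^*$. Similarly $\lim_{t\to-\infty}y_t(h)\leq-y^*$.

Given $s\in(-y^*,y^*)$, we can therefore translate $\mu_h$ by an even vector so that $y_{-1}(h)\leq s\leq y_0(h)$. Let $h\to0$ along a subsequence for which the translated measures converge. The limit is a Gibbs measure for activity $\gl$, invariant under even horizontal translations. Its means $y_t=\E Y_t^n$ are nondecreasing, with $y_{-1}\leq s\leq y_0$. It also inherits the bound of Lemma~\ref{layers}, so the ergodic averages $Y_t$ are a.s.\ equal to $y_t$. This is the first assertion of Theorem~\ref{lattice}.

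The $Y_t$ are tail measurable, so almost every extremal component of this measure has the same profile $(y_t)$. If for some $s$ the profile is not constant then, being monotone, it has infinitely many distinct even shifts. Otherwise every $s\in(-y^*,y^*)$ occurs as a constant profile. In both cases there are infinitely many extremal Gibbs measures.\qed

\bigskip\noindent
{\em Proof of Corollary~\ref{ising}.}
Everything in this section applies to the Ising model, with the usual order, $h$ the magnetic field, $Y_t^n$ the average spin, and $y^*>0$ the spontaneous magnetization. The measures are now invariant under all horizontal translations. Take $s=0$. If the resulting measure were translation invariant, it would have $Y_0=0$ a.s. But Bodineau \cite{Bod} proved that every translation-invariant Gibbs measure of the Ising model on $\Z^d$ is a mixture of the plus and minus measures, and for such a mixture $|Y_0|=y^*$ a.s.\qed

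\end{document}
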